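\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{pop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\Ad}{Ad}
\setlist[enumerate]{label=(\roman*)}

\title[Diameter rigidity with a fixed point at infinity]{Diameter rigidity for cocompact Hadamard spaces with a fixed point at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

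\begin{document}

\begin{abstract}
We prove the Diameter Rigidity Conjecture of Ballmann and Buyalo for every cocompact group of isometries that fixes a point at infinity, and hence for every non-unimodular closed cocompact group. This extends Heber's theorem on homogeneous manifolds to singular spaces and to groups that need not be amenable.
\bigskip

\noindent
\emph{Keywords:} $\mathrm{CAT}(0)$ spaces, rank rigidity, Tits boundary, buildings, locally compact groups
\medskip

\noindent
\emph{MSC2020:} 53C23, 53C24, 20F67, 51E24, 22D05
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Rank rigidity theorems say that a non-positively curved space with many flats and enough symmetry must be one of a few standard models. The first such theorem is due to Ballmann \cite{Bal85} and Burns--Spatzier \cite{BS87} and concerns manifolds of finite volume. It was extended to groups satisfying the duality condition by Eberlein--Heber \cite{EH90}, and to homogeneous manifolds by Heber \cite{Heb93}.

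Call a proper, geodesically complete $\mathrm{CAT}(0)$ space a \emph{Hadamard space}. The Diameter Rigidity Conjecture of Ballmann--Buyalo \cite{BB08} concerns a Hadamard space whose Tits boundary has diameter $\pi$, which means that every line bounds a flat half-plane. It predicts that if some group of isometries has full limit set, then the space is a product, a symmetric space or a Euclidean building. The symmetry assumption cannot be dropped \cite{BB99,BB00}. After work on polyhedra \cite{BB95,BB00}, cube complexes \cite{CS11} and spaces with periodic flats \cite{Sta24a,Sta24b}, the conjecture was recently proved for discrete cocompact groups by Cavallucci--Lytchak--Stadler \cite{CLS26a}, see also \cite{CLS26b}. For non-discrete groups, Caprace--Monod \cite{CM15} classified the Hadamard spaces with a cocompact amenable group, provided that the full isometry group fixes no point at infinity.

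Fixed points at infinity are a real obstacle here. For a discrete cocompact group they come only from Euclidean factors, whereas every non-unimodular closed cocompact group has one \cite{CM13}. In their presence, one can no longer hope to detect a line of rank one as the axis of an isometry. For example, the homogeneous metric
\[
dt_1^2+dt_2^2+e^{2t_1}dx^2+e^{2(t_1+t_2)}dy^2
\]
on $\R^4$ is non-positively curved, irreducible and not symmetric, but its Tits boundary is connected, so no isometry has an axis of rank one. Heber's proof deals with such examples by means of Jacobi fields and Lie algebras, and does not apply to singular spaces.

In this paper we settle the conjecture for all cocompact groups with a fixed point at infinity.

\begin{thm}\label{thm:intro}
Let $X$ be a Hadamard space whose Tits boundary has diameter $\pi$. If some group acts cocompactly by isometries on $X$ and fixes a point at infinity, then $X$ is a non-trivial product, or a symmetric space or Euclidean building of rank at least $2$.
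\end{thm}

This is restated and proved as Theorem~\ref{thm:main}. Together with \cite{CLS26a} and \cite{CM09}, it gives the conjecture for every cocompact Hadamard space whose isometry group is not simultaneously totally disconnected, unimodular and non-discrete (Corollary~\ref{cor:cocompact}).

The proof has two parts. We start from the Levi decomposition $G=NL$ of Caprace--Monod, where $L$ acts cocompactly on a parallel set $P$. A priori, $P$ is the product of a line with an arbitrary cocompact Hadamard space. A convexity argument for Haar measures shows that $N$ splits into finitely many weight subgroups along \emph{every} line of $P$ (Corollary~\ref{cor:weights}). If $X$ is irreducible, this forces $\partial P$ to be a building and $\partial X$ to be a spherical polyhedron governed by a finite set of roots (Proposition~\ref{pop:links}). These roots play the role of those of Azencott--Wilson \cite{AW76} for homogeneous manifolds. In the second part we show that if a link of this polyhedron has diameter greater than $\pi$, then so does every irreducible link of one dimension more that contains it (Proposition~\ref{pop:propagation}). Hence either $\partial X$ has diameter greater than $\pi$, or all its one-dimensional links have diameter $\pi$ and it is a building.

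\section{Preliminaries}
We fix notation and collect the known results that will be used. General references are \cite{Bal95,BH99,KL97}.

Let $X$ be a proper $\mathrm{CAT}(0)$ space. Its boundary $\partial X$ carries the cone topology, to which all limits refer unless stated otherwise, and the Tits metric $|\cdot,\cdot|$. We write $\angle=\min\{\pi,|\cdot,\cdot|\}$ and call $p,q$ \emph{antipodes} if $\angle(p,q)=\pi$. The Tits metric is $\mathrm{CAT}(1)$ and lower semi-continuous, and points at finite distance are joined by a Tits geodesic. Points at distance greater than $\pi$ are joined by a line in $X$, and a line bounds a flat half-plane if and only if its ends have distance $\pi$, see \cite[Section II.4]{Bal95}. The parallel set of a line or flat $F$ is denoted by $\mathcal P(F)$. It is the product of $F$ with a cross section, whose boundary is the set of points at distance $\pi/2$ from all of $\partial F$.

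If $f$ is a convex Lipschitz function on $X$, its \emph{slope} at $p\in\partial X$ is $\lim_{t\to\infty}f(c(t))/t$, where $c$ is any ray to $p$. The slope is lower semi-continuous, is Lipschitz for $\angle$, and extends to a convex, positively homogeneous function on the Euclidean cone over $(\partial X,\angle)$.

By the \emph{lune lemma} \cite[Lemma 2.5]{BB99}, two geodesics of length $\pi$ in a $\mathrm{CAT}(1)$ space that have the same ends and make an angle less than $\pi$ bound a spherical lune. A round sphere whose dimension equals that of the ambient $\mathrm{CAT}(1)$ space is called \emph{full}. Every point has an antipode in every full sphere, and a space covered by full spheres is geodesically complete \cite[Lemma 2.1]{BL06}. The boundary of a cocompact proper $\mathrm{CAT}(0)$ space is finite-dimensional and contains a full sphere \cite[Theorem C]{Kle99}.

\begin{thm}[Recognising buildings]\label{thm:recognition}\leavevmode
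\begin{enumerate}
\item\label{Lyt} \cite{Lyt05} A finite-dimensional, geodesically complete $\mathrm{CAT}(1)$ space is a spherical join or a spherical building if it has a non-empty proper closed subset that contains all antipodes of its points.
\item\label{CL} \cite{CL01} Let $Z$ be a connected, piecewise spherical $\mathrm{CAT}(1)$ complex of dimension $d\geq1$ in which every $(d-1)$-cell lies in at least two $d$-cells. Suppose that all links of positive dimension are connected and that all one-dimensional links (or $Z$ itself, if $d=1$) have diameter $\pi$. Then $Z$ is a spherical building.
\item\label{Leeb} \cite[Proposition 2.3.7]{KL97}, \cite{Lee00} Let $X$ be a Hadamard space which is not a non-trivial product. Then $\partial X$ is not a non-trivial join. If $\partial X$ is a spherical building of positive dimension, then $X$ is a symmetric space or a Euclidean building.
\end{enumerate}
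\end{thm}

The next two facts are known, cf.\ \cite[Section 6]{CM09} and \cite[Section 3]{Sta24a}. Their proofs are short, so we give them.

\begin{lem}[Small compact groups fix large balls]\label{lem:small}
Let $X$ be a Hadamard space. A compact group of isometries which moves all points of $B(o,\rho+2)$ by less than $1/2$ fixes $B(o,\rho)$ pointwise.
\end{lem}
\begin{proof}
Taking circumcentres of orbits, we see that each point of $B(o,\rho+2)$ is within $1/2$ of the fixed set $F$. If $x\in B(o,\rho)\setminus F$, extend the shortest segment from $F$ to $x$ to length $1$. Its endpoint has distance $1$ from $F$, a contradiction.
\end{proof}

\begin{lem}[Aiming lines]\label{lem:aim}
Let $X$ be a Hadamard space and $q,p'\in\partial X$. There is a limit $p''$ of endpoints of lines starting at $q$ such that $\angle(p',p'')\leq\pi-\angle(q,p')$.
\end{lem}
\begin{proof}
Let $c$ be a ray to $p'$. Spaces of directions are geodesically complete and each direction is tangent to a ray \cite{LN19}. So there is a line from $q$ through $c(t)$ whose endpoint $p_t$ satisfies $\angle_{c(t)}(p',p_t)=\pi-\angle_{c(t)}(q,p')$. For $t'\leq t$ we have $\angle_{c(t')}(p',p_t)\leq\angle_{c(t)}(p',p_t)$. Let $t\to\infty$ along a subsequence, and then $t'\to\infty$.
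\end{proof}

\section{Levi decomposition}
From now on, $X$ is a Hadamard space and $G\leq\Isom(X)$ is a closed cocompact subgroup fixing $s\in\partial X$. Fix a line ending at $s$. Let $P$ be its parallel set, $o\in P$ a base point, and $L\leq G$ the stabiliser of its other end. Let $\Psi_t\colon X\to X$ move each point by $t\geq0$ towards $s$. On $P$ this extends to a group of translations $\tau_t(z)=z+ts$, which commutes with $L$. We write $\bar L$ for the image of $L$ in $\Isom(P)$, and $H$ for the closure of $\bar L\tau_\R$. Finally, set $D_g(x)=d(x,gx)$.

The first two parts of the following statement are due to Caprace--Monod \cite{CM09,CM13}, and the retraction goes back to \cite{Lee00}.

\begin{pop}[Levi decomposition]\label{pop:levi}\leavevmode
\begin{enumerate}
\item\label{levi1} $L$ acts cocompactly on $P$, and $H/\bar L$ is a compact abelian group. In particular, for every identity neighbourhood $O\subseteq H$, the set of $t$ with $\tau_t\in\bar LO$ has bounded gaps.
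\item There is a $1$-Lipschitz retraction $r\colon X\to P$ such that $N=\{n\in G:rn=r\}$ is closed and normal and $G=NL$. The parallel set of any line ending at $s$ is $nP$ for some $n\in N$. In particular, $X=NP$.
\item\label{levi3} For all $R,\eps>0$ there is $T$ such that $D_n(z)\leq R$ implies $D_n(z+Ts)\leq\eps$, for all $n\in N$ and $z\in P$.
\item $P$ is geodesically complete.
\end{enumerate}
\end{pop}
\begin{proof}
(i) Let $\ell,\ell'$ be lines ending at $s$ and let $R_0$ exceed the diameter of $X/G$. Choose $g_j\in G$ with $d(g_j\ell'(-j),\ell(-j))\leq R_0$. The same bound holds at all later times, so a subsequence converges to some $g$ with $d(g\ell'(t),\ell(t))\leq R_0$ for all $t$. Thus $L$ is cocompact on $P$, and $G$ is transitive on the parallel sets of lines ending at $s$. The claim about $H$ follows, since $\tau_\R$ centralises $\bar L$.

(ii) Choose $t_j\to\infty$ and $a_j\in L$ with $a_j^{-1}\tau_{t_j}\to\mathrm{id}_P$. A subsequence of $a_j^{-1}\Psi_{t_j}$ converges to a $1$-Lipschitz map $r$ which is the identity on $P$. The rays $t\mapsto a_j^{-1}\Psi_{t_j+t}(x)$ converge to a line parallel to the given one, so $r(X)=P$. Moreover,
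\begin{equation}\label{eq:r}
d(rx,ry)=\lim_{t\to\infty}d(\Psi_tx,\Psi_ty)\,.
\end{equation}
This characterises $r$, so $r$ commutes with $L$. For $g\in G$, a subsequence of $a_j^{-1}ga_j$ converges to some $m\in G$ with $mr=rg$. Then $m$ preserves $P$, so $m\in L$ and $m^{-1}g\in N$. The relation $mr=rg$ also shows that $N$ is normal.

(iii) By \eqref{eq:r}, $D_n(z+ts)$ decreases to $0$. Using $L$ we may confine $z$, and hence $n$, to a compact set. Now apply Dini's theorem.

(iv) Write $P=\R s\times Y'$ and let $y_0\neq y_1$ be points of $Y'$. Put $m=(0,y_1)$, $a=(T,y_0)$ and $l=d(a,m)$. Choose $x=nz\in X$, with $n\in N$ and $z\in P$, such that $m$ is the midpoint of $[a,x]$. The Busemann function $b$ of $s$ is convex, so $b(x)-b(m)\geq T$. Comparison gives
\[
d(\Psi_lx,m)^2\leq 2l^2-2l\,(b(x)-b(m))\leq 2l(l-T)\leq 2\,d(y_0,y_1)^2 .
\]
Since $\Psi_lx=n\,r(\Psi_lx)$, the number $D_n(m)$ is bounded independently of $T$. By (iii), $D_n(a)\to0$ as $T\to\infty$. So the midpoint of $[x,na]$ tends to $m$ and, after applying $r$, so does the midpoint of $[z,a]$. In the limit, $[y_0,y_1]$ extends to twice its length.
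\end{proof}

\begin{dfn}[Heights and slopes]
The \emph{height} of $n\in N$ at $z\in P$ is
\[
h_n(z)=\inf\{t\in\R: D_n(z+ts)\leq1\}\,.
\]
Its slope at $p\in\partial P$ is denoted by $\sigma_n(p)$. We write $K\leq N$ for the compact subgroup fixing $P$ pointwise, and $N_p$ for the stabiliser of $p$ in $N$.
\end{dfn}

\begin{lem}[Properties of heights]\label{lem:heights}
There is a constant $C$ such that the following hold.
\begin{enumerate}
\item If $n\in K$, then $h_n\equiv-\infty$. Otherwise $h_n$ is finite, convex and $C$-Lipschitz, and $h_n(z+ts)=h_n(z)-t$.
\item $h_{n^{-1}}=h_n$, $h_{nm}\leq\max\{h_n,h_m\}+C$, and $h_{gng^{-1}}(gz)=h_n(z)$ for $g\in L$.
\item Upper bounds on $h_n(z)$ and on $D_n(z)$ imply each other, and $D_n(z)\to0$ as $h_n(z)\to-\infty$, uniformly in $n$ and $z$.
\item For $p\in\partial P$, the conditions $\sigma_n(p)\leq0$, $np=p$ and $np\in\partial P$ are equivalent.
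\end{enumerate}
\end{lem}
\begin{proof}
The function $D_n$ is convex. If it is bounded on one line $z+\R s$, then it is bounded, hence constant, hence zero on all of them. Proposition~\ref{pop:levi}\ref{levi3} provides $T$ with $h_n(z')\leq h_n(z)+T$ whenever $d(z,z')\leq1/4$. As $P$ is geodesically complete, the convex function $h_n$ is then $4T$-Lipschitz. Parts (ii) and (iii) follow from the same proposition and $D_{nm}\leq D_n+D_m$. For (iv), use (iii) and $rn=r$.
\end{proof}

Let $E_0$ be the space of translations of $P$ that commute with $L$. Then $P=E_0\times Y$, and $L$ acts on $E_0$ through a homomorphism $\chi\colon L\to E_0$. \emph{We choose the fixed point $s$ of $G$ so that $\dim E_0$ is maximal.}

\begin{lem}[Fixed points of the Levi factor]\label{lem:fixed}
Every point of $\partial P$ fixed by $L$ lies in $\partial E_0$.
\end{lem}
\begin{proof}
Otherwise $L$ fixes some $u\in\partial Y$. Let $s'\neq s$ be a point of the Tits segment $[s,u]$ so close to $s$ that all $\sigma_n(s')$ are negative. Then $G=NL$ fixes $s'$, and along each ray to $s'$ in $X=NP$ the distance to $P$ tends to $0$. So the parallel set of a line in $P$ from some point $q$ to $s'$ lies in $P$, and has the form $E_0\times\R u\times Y'$. By Lemma~\ref{lem:heights}, the stabiliser of $q$ in $G$ lies in $KL=L$. It therefore fixes $\partial E_0$ and $u$, contradicting maximality.
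\end{proof}

\begin{lem}[Convex characters are linear]\label{lem:characters}
Let $\Delta\colon L\to\R$ be a continuous homomorphism. Let $w$ be an $L$-invariant, lower semi-continuous function on $\partial P$ whose homogeneous extension is convex. Suppose that
\begin{equation}\label{eq:character}
w(p)\leq\liminf_{j\to\infty}\frac{\Delta(g_j)}{d(o,g_jo)}\qquad\text{whenever }g_jo\to p\,,
\end{equation}
with equality if the points $g_jo$ stay at bounded distance from a ray. Then $w(p)+w(q)=0$ whenever $p,q$ are the ends of a line in $P$.
\end{lem}
\begin{proof}
For $v\in E_0$ choose $g_v\in L$ with $g_vo$ at bounded distance from $o+v$. The map $v\mapsto\Delta(g_v)$ is locally bounded and additive up to a bounded error, so it is within a constant of a linear form $\rho$. Regard $\rho$ as an affine function on $P$. Then $w=\rho$ on $\partial E_0$.

Suppose that $\Delta(g)<\rho(\chi(g))$ for some $g$. By \eqref{eq:character}, $w-\rho$ is negative at any limit point of $g^jo$. A convex homogeneous function attains a negative minimum on the unit sphere at most once. So the minimum point of $w-\rho$ is fixed by $L$ and lies outside $\partial E_0$, contradicting Lemma~\ref{lem:fixed}. Hence $\Delta=\rho\circ\chi$ and $w=\rho$.
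\end{proof}

\section{Weights along lines}
Here we decompose $N$ along an arbitrary line of $P$. No recurrence of the line is available, and Lemma~\ref{lem:characters} takes its place.

An automorphism of a locally compact group is \emph{compacting} if every forward orbit eventually stays in a fixed compact set. We use the following result from \cite[Section 6]{CCMT15}. Suppose that a locally compact group $N$ has a compacting automorphism and that the resulting group $N\rtimes\Z$ has no non-trivial compact normal subgroup. Then $N$ has a closed cocompact subgroup $N_c\times N_d$, where $N_c$ is a simply connected nilpotent Lie group, $N_d$ is totally disconnected, and both are characteristic.

This applies to our group $N$. Indeed, let $a$ be one of the elements $a_j$ above, with $j$ large. For $n\notin K$ we have $h_n(a^io)\to\mp\infty$ as $i\to\pm\infty$. So $a^{-i}na^i$ accumulates only in $K$ as $i\to\infty$, uniformly on compact sets. Moreover, a compact subgroup normalised by $a$ lies in $K$, and if it is normal in $N$, it acts trivially on $X=NP$. The uniform convergence also shows that $K$ surjects onto the compact group $N/(N_c\times N_d)$. Thus
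\begin{equation}\label{eq:NcNd}
N=(N_c\times N_d)\,K\,.
\end{equation}

\begin{lem}[The connected part]\label{lem:connected}
Let $p,q$ be the ends of a line in $P$. Then $N_c=(N_c)_p(N_c)_q$, and $\sigma_n(p)$ takes at most $\dim N_c$ finite values for $n\in N_c$.
\end{lem}
\begin{proof}
Let $\mathfrak n$ be the Lie algebra of $N_c$, and write $h_v,\sigma_v$ for $h_{\exp v},\sigma_{\exp v}$. Choose a continuous, $L$-equivariant family of Euclidean norms $\|\cdot\|_z$ on $\mathfrak n$, indexed by $z\in P$. By cocompactness, $|h_v(z)|$ is bounded on the set where $\|v\|_z=1$. An element $\exp v$ fixes a point of $\partial P$ if and only if $\|v\|$ is bounded along a ray to that point. So stabilisers correspond to subalgebras. Since $\sigma_v(p)\leq t$ means that $\exp v$ fixes the direction of $p+ts$, there are at most $\dim\mathfrak n$ finite slopes.

Apply Oseledets' theorem to the flow $\tau$ on the compact space $P/L$. For some $z$ we obtain a splitting $\mathfrak n=\bigoplus_\theta\mathfrak n_\theta$ with
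\[
\log\|v\|_{z+ts}=\log\|v\|_z-\theta t+o(t)\qquad(v\in\mathfrak n_\theta,\ t\to\pm\infty)\,.
\]
Norms at points of bounded distance are comparable, so the splitting does not depend on $z$. It is therefore $L$-invariant, and the error term is uniform in $z$ and $v$. All $\theta$ are positive by Proposition~\ref{pop:levi}\ref{levi3}. Consequently, for $v\in\mathfrak n_\theta$,
\begin{equation}\label{eq:hnorm}
\theta\,h_v(z)=\log\|v\|_z+o(\log\|v\|_z)+O(1)\,.
\end{equation}

Fix $\theta$. By \eqref{eq:hnorm}, the slopes at a point $p'\in\partial P$ filter $\mathfrak n_\theta$ by subspaces. Let $w(p')$ be the minimum of $\theta\sum_i\sigma_{v_i}(p')$ over all bases $(v_i)$ of $\mathfrak n_\theta$. It is attained by every basis adapted to the filtration. Any two filtrations have a common adapted basis, so $w$ is convex. An adapted basis can be taken orthonormal at $o$, and then $h_{v_i}(c(t))\leq O(1)+t\sigma_{v_i}(p')$ along the ray $c$ from $o$ to $p'$. This inequality passes to limits, so $w$ is lower semi-continuous.

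Put $\Delta(g)=-\log|\det\Ad g|_{\mathfrak n_\theta}|$, and let $g_jo\to p'$. Choose bases which are orthonormal at $o$ and orthogonal at $g_jo$, so that the logarithms of their norms at $g_jo$ add up to $\Delta(g_j)$. Applying \eqref{eq:hnorm} and the convexity of heights on $[o,g_jo]$, and passing to a limit basis, we obtain \eqref{eq:character}. Equality along rays follows from Hadamard's inequality. By Lemma~\ref{lem:characters}, $w(p)+w(q)=0$.

For a basis adapted to both $p$ and $q$, the non-negative numbers $\sigma_{v_i}(p)+\sigma_{v_i}(q)$ thus all vanish. So each $\exp v_i$ fixes $p$ or $q$, and the Lie algebras of the two stabilisers span $\mathfrak n$. In a simply connected nilpotent group this implies the asserted product decomposition.
\end{proof}

The next argument shows, in the language of Willis \cite{Wil94}, that point stabilisers in $N_d$ are tidy along every line.

\begin{lem}[The totally disconnected part]\label{lem:disconnected}
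There is a number $J$ with the following property. If $p,q$ are the ends of a line $\ell$ in $P$, then $N_d=(N_d)_p(N_d)_q$, and $\sigma_n(p)$ takes at most $J$ finite values for $n\in N_d$.
\end{lem}
\begin{proof}
Let $V_z$ be the stabiliser of $z\in P$ in $N_d$. By Lemma~\ref{lem:small}, pointwise stabilisers of balls are compact and open in $N_d$. Hence the convex function $k_n(z)=\inf\{t:n\in V_{z+ts}\}$ differs from $h_n$ by a uniformly bounded amount. Let $\vol$ be a Haar measure on $N_d$. Conjugation by $L$ scales it by a character, so as in the proof of Lemma~\ref{lem:characters} we have $\log\vol V_{o+ts}=\kappa t+O(1)$ for some $\kappa\geq0$. Fix a translation invariant mean $\mathrm M_t$ on $L^\infty(\R)$ and define
\[
f(x,y)=\mathrm M_t\big[\log\vol(V_{x+ts}\cap V_{y+ts})-\kappa t\big]\,.
\]

\underline{Step 1:} If $m$ is the midpoint of $[x,y]$, then $2f(x,m)\geq f(x,x)+f(x,y)$.

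Put $F(b)=f(x,y+bs)$, so that $f(x+as,y+bs)=\kappa a+F(b-a)$, and $F(b)=f(x,x)$ for large $b$. Fix $\delta>0$. The index of $V_{x-\delta s}\cap U$ in $V_x\cap U$ increases with the subgroup $U$. Hence the increments $F(b+\delta)-F(b)$ lie in $[0,\kappa\delta]$ and decrease in $b$. Since $m$ is the midpoint of $x_j=x-j\delta s$ and $y+j\delta s$, the group $V_{x_j}\cap V_m$ contains $V_{x_j}\cap V_{y+j\delta s}$. The same monotonicity of the index gives
\[
f(x_j,m)-f(x_{j+1},m)\geq\kappa\delta-\big(F((2j+1)\delta)-F(2j\delta)\big)\,.
\]
For large $j$ we have $f(x_j,m)=f(x,x)-\kappa j\delta$. Summing over $j$ yields
\[
f(x,m)\geq f(x,x)-\tfrac12\big(f(x,x)-f(x,y)\big)-\kappa\delta\,,
\]
and we let $\delta\to0$.

\underline{Step 2:} $V_m=(V_x\cap V_m)(V_m\cap V_y)$.

The two factors intersect in $V_x\cap V_y$. Computing the measure of their product and using Step 1, we find
\begin{equation}\label{eq:tidy}
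f(m,m)\geq f(x,m)+f(m,y)-f(x,y)\geq\tfrac12\big(f(x,x)+f(y,y)\big)\,.
\end{equation}
So $-f(z,z)$ is a convex Lipschitz function, and $L$ changes it by a character. Lemma~\ref{lem:characters} applies to its slope and shows that it is affine on every line. Hence equality holds in \eqref{eq:tidy}.

Suppose that some $n\in V_{m-\delta s}$, with $\delta>0$, is not in the product. Consider triples $(x',m',y')$ close to $(x,m,y)$. Their stabilisers are unions of cosets of one open subgroup, taken from a finite list. So $V_{x'}\subseteq V_x$, $V_{y'}\subseteq V_y$ and $n\in V_{m'}\subseteq V_m$, and the product for $(x',m',y')$ misses a definite fraction of $V_{m'}$. By Proposition~\ref{pop:levi}\ref{levi1}, the set of $t$ for which $(x,m,y)+ts$ is an $L$-translate of such a triple has positive mean. This makes the first inequality in \eqref{eq:tidy} strict, a contradiction. Now shift the triple by $\delta s$ and let $\delta\to0$.

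Letting $x\to p$ and $y\to q$ along a line through $m$, compactness gives $V_m\subseteq(N_d)_p(N_d)_q$. This holds on each of the lines $\ell+ts$, so $N_d=(N_d)_p(N_d)_q$.

\underline{Step 3:} The number of slopes is bounded.

We first note that each $g_0$ in the identity component $H^\circ$ changes $h_n$ by a bounded function, for $n\in N_d$. Indeed, for $g\in\bar L$ we have $g_0go=[g_0,g]\,gg_0o$. The commutator lies in $\bar L^\circ$, since $H/\bar L$ is abelian. And $L^\circ$ centralises $N_d$, so it preserves $h_n$.

We may assume that $\ell(0)$ lies in a fixed compact set and $\ell(\infty)=p$. Let $\lambda=\sigma_n(p)$ be finite and $\mu<\lambda$. Splitting $n$ along the line $\ell(t)+\mu ts$ produces $n'\in N_d\setminus K$ such that all slopes of $h_{n'}\circ\ell$ lie in $[\mu,\lambda]$. A conjugate $\tilde n$ of $n'$ under $L$ has uniformly bounded height at $o$ and has the same property along $c\ell$, where $c$ lies in a fixed compact subset of $H$.

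By the Gleason--Yamabe theorem and Lemma~\ref{lem:small}, $H$ has a compact subgroup $U$ which fixes a prescribed large ball pointwise and for which $H^\circ U$ is open. Write $c=g_0uc_i$ with $g_0\in H^\circ$, $u\in U$ and $c_i$ from a fixed finite set. By the previous observation, all slopes of $k_{\tilde n}$ along $uc_i\ell$ lie in $[\mu,\lambda]$. Near time $0$ this line agrees with $c_i\ell$. There, $k_{\tilde n}$ depends only on the coset of $\tilde n$ modulo a fixed open subgroup, and $\tilde n$ lies in a fixed compact set. So $[\mu,\lambda]$ meets a set of at most $J$ numbers that depends only on $\ell$, where $J$ is independent of $\ell$. Let $\mu\to\lambda$.
\end{proof}

\begin{lem}[No cancellation]\label{lem:cancel}
Let $\ell$ be a line in $P$ and $c>0$. Suppose that all slopes of $h_a\circ\ell$ are at most $\mu$ and all slopes of $h_b\circ\ell$ are at least $\mu+c$. Then on $\ell$ both $h_{ab}$ and $h_{ba}$ differ from $\max\{h_a,h_b\}$ by at most a constant depending only on $c$.
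\end{lem}
\begin{proof}
Where $|h_a-h_b|>C$, this follows from Lemma~\ref{lem:heights}(ii). Every point of $\ell$ is within $2C/c+1$ of such a point, and heights are $C$-Lipschitz.
\end{proof}

For a line $\ell$ in $P$, let $N_\lambda(\ell)$ be the subgroup of all $n\in N$ for which $h_n(\ell(t))-\lambda t$ is constant, possibly $-\infty$. The set of \emph{weights} at $p\in\partial P$ is $\Wt(p)=\{\sigma_n(p):n\in N\setminus K\}$.

\begin{cor}[Weight decomposition]\label{cor:weights}
Suppose that $N\neq K$, and let $\ell$ be a line in $P$ from $q$ to $p$.
\begin{enumerate}
\item\label{wt1} $\Wt(p)=\{\lambda_1<\dots<\lambda_m\}$ has uniformly bounded cardinality and equals $-\Wt(q)$. Every $n\in N$ is a product $n_1\cdots n_m$ with $n_i\in N_{\lambda_i}(\ell)$. On all lines parallel to $\ell$ we have $h_n=\max_ih_{n_i}+O(1)$, with a constant depending only on $\Wt(p)$.
\item\label{wt2} For each finite $A\subseteq\R$, the set $\{p':\Wt(p')\subseteq A\}$ is closed in $\partial P$.
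\item\label{wt3} The heights at $o$ of the elements of $N_{\lambda_i}(\ell)\setminus K$ are unbounded above and below.
\end{enumerate}
\end{cor}
\begin{proof}
(i) The projections of $N_c\times N_d$ are continuous and $L$-equivariant, so an element fixes a point of $\partial P$ exactly when both its components do. By \eqref{eq:NcNd} and Lemmas~\ref{lem:connected} and~\ref{lem:disconnected}, the functions $h_n\circ\ell$ have boundedly many asymptotic slopes at $\pm\infty$. Let $A_\mu$ and $B_\mu$ be the subgroups on which all slopes of $h_n\circ\ell$ are at most $\mu$ and at least $\mu$, respectively. The same lemmas, applied to the line $\ell(t)+\mu ts$, give $N=A_\mu B_\mu$. Use this successively for values of $\mu$ between consecutive asymptotic slopes. This yields the product decomposition, and Lemma~\ref{lem:cancel} gives the rest.

(ii) Let $\ell_j\to\ell$ be lines with weights in $A$, and $n\in N_\lambda(\ell)\setminus K$. Each $h_n\circ\ell_j$ is within a fixed constant of a maximum of affine functions with slopes in $A$. Then so is $h_n\circ\ell$, whence $\lambda\in A$.

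(iii) Let $n\in N_{\lambda_i}(\ell)\setminus K$ and choose $a\in L$ with $a^{-1}\tau_t$ close to the identity. On a long interval of $\ell$, the height of $ana^{-1}$ is close to $h_n+t$. By (i), its $i$-th factor has height $t+O(1)$ at $o$. By Proposition~\ref{pop:levi}\ref{levi1}, we can let $t\to\pm\infty$.
\end{proof}

\section{Roots and apartments}
We now turn the weights into a description of $\partial X$. In this section and the next, \emph{$X$ is neither a line nor a non-trivial product}. In particular, $X\neq P$ and $N\neq K$.

\begin{lem}[Slopes separate points]\label{lem:separate}
If $\sigma_n(p)=\sigma_n(p')$ for all $n\in N$, then $p=p'$. Consequently, the sets in Corollary~\ref{cor:weights}\ref{wt2} are uniformly discrete for the Tits metric.
\end{lem}
\begin{proof}
Suppose that $p\neq p'$, and let $\ell,\ell'$ be lines through $o$ ending at these points. For $n\in N_\lambda(\ell)$ and $t\geq0$, convexity gives $h_n(\ell'(t))\leq h_n(o)+\lambda t=h_n(\ell(t))$. By Corollary~\ref{cor:weights}\ref{wt1} and symmetry, $|h_n(\ell'(t))-h_n(\ell(t))|$ is bounded uniformly in $n\notin K$ and $t\geq0$. So the weights of a line through $\ell(t)$ and $\ell'(t)$ tend to $0$. Translating by $L$ and passing to a limit, we find a line on which all heights are constant. Thus $Z=\{p:\Wt(p)=\{0\}\}$ is non-empty.

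For $x\in P$, let $Y_x$ be the set of points at which all heights agree with those at $x$. A line through two points of $Y_x$ has no weight other than $0$, so it lies in $Y_x$ and ends in $Z$. Conversely, every ray from $x$ to $Z$ lies in $Y_x$. So $Y_x$ is closed, convex and geodesically complete, and it is the union of these rays. Since $N$ fixes $Z$ pointwise, the sets $nY_x$ are all at finite Hausdorff distance from each other, hence parallel. They cover $X$, so $Y_o$ is a factor of $X$, see \cite[Section 2.3]{KL97}. It is neither a point nor all of $X$, a contradiction.

The last claim follows because the $\sigma_n$ are uniformly Lipschitz.
\end{proof}

\begin{pop}[Structure of the parallel set]\label{pop:P}
$P$ is a product of a Euclidean space, irreducible symmetric spaces and Euclidean buildings of higher rank, and Gromov hyperbolic spaces with perfect boundary.
\end{pop}
\begin{proof}
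Let $p,q\in\partial P$ be antipodes. Lemma~\ref{lem:aim} with $p'=p$ and Corollary~\ref{cor:weights} give $\Wt(p)\subseteq-\Wt(q)$. By symmetry,
\begin{equation}\label{eq:antipodes}
\Wt(p)=-\Wt(q)\,.
\end{equation}
Now let $p'$ be Tits-close to $p$. The point $p''$ of Lemma~\ref{lem:aim} has $\Wt(p'')\subseteq\Wt(p)$ and $\angle(p',p'')\leq\pi-\angle(q,p')\leq\angle(p,p')$. So $p''=p$ by Lemma~\ref{lem:separate}, and $p'$ lies on a geodesic from $p$ to $q$.

Given $q$, choose the antipode $p$ in a full sphere. By the lune lemma, the geodesics from $p$ to $q$ that start in this sphere sweep out a full sphere through $q$. Hence $\partial P$ is geodesically complete.

Decompose $P$ into its Euclidean and irreducible factors. Isometries permute them \cite{FL08}, so each is cocompact. If the boundary of an irreducible factor has positive dimension, then by \eqref{eq:antipodes} and Lemma~\ref{lem:separate} it has a non-empty discrete subset containing all antipodes of its points. Theorem~\ref{thm:recognition}\ref{Lyt} and~\ref{Leeb} then apply. The other factors contain no flat plane. They are thus hyperbolic \cite[Theorem III.H.1.5]{BH99}, and have perfect boundary as they are not lines.
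\end{proof}

In particular, $\partial P$ is the join of a sphere and a thick spherical building. Let $\mathcal W$ be its Weyl group, acting on a Euclidean space $E$. A \emph{frame} is an isometric embedding $\varphi\colon E\to P$ whose boundary map, also written $\varphi\colon S(E)\to\partial P$, is a chart of this building. Here $S(\cdot)$ denotes the unit sphere. We regard $s$ as a $\mathcal W$-invariant vector of $E$. The following properties can be checked factor by factor, cf.\ \cite{KL97}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Two points of the same type have a common antipode \cite[Proposition 3.30]{Tit74}.
\item\label{P2} The half-apartments of $\partial P$ bounded by a given wall form a perfect set.
\item\label{P3} There is $R_0$ such that, if $L$-translates $\ell_i$ of lines of a fixed type converge to $\ell$, then each point of $\mathcal P(\ell)\cap P$ is within $R_0$ of $\mathcal P(\ell_i)\cap P$ for infinitely many $i$.
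\end{enumerate}
For \ref{P3}, pass to a subsequence along which the type in each non-Euclidean factor is constant. In a symmetric space, the isometry group is transitive on lines of a given type. In a building, a point has only finitely many directions of each type, so if it sees the ends of $\ell$ at angle $\pi$, it eventually does so for $\ell_i$. In a hyperbolic space, cross sections are uniformly bounded.

\begin{pop}[Root decomposition]\label{pop:roots}
There is a finite, $\mathcal W$-invariant set of linear forms $\alpha$ on $E$, with $\alpha(s)=1$, such that the following holds for every frame $\varphi$. Let $N_\alpha$ be the group of all $n\in N$ for which $h_n\circ\varphi+\alpha$ is constant. Then $N_\alpha\neq K$. If the numbers $\alpha(v)$ are distinct, then every $n\in N$ is a product of elements $n_\alpha\in N_\alpha$, ordered by decreasing $\alpha(v)$. The fixed set of $n$ in $\varphi(S(E))$ is the intersection of the hemispheres $\{\alpha\geq0\}$ for which $n_\alpha\notin K$.
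\end{pop}
\begin{proof}
By \ref{P1} and \eqref{eq:antipodes}, $\Wt(\varphi(v))$ does not depend on $\varphi$. Choose $v_0$ for which it has maximal cardinality, and let $n_i\notin K$ lie in the $i$-th weight subgroup of the line $\varphi(\R v_0)$. For $v$ near $\pm v_0$, the numbers $\sigma_{n_i}(\varphi(v))$ are distinct, so they exhaust $\Wt(\varphi(v))$. By \eqref{eq:antipodes}, the convex homogeneous function $\sigma_{n_i}\circ\varphi$ is odd near $v_0$. It is therefore a linear form $-\alpha_i$, which does not depend on $n_i$ or $\varphi$, and $h_{n_i}\circ\varphi$ is affine. By Corollary~\ref{cor:weights}\ref{wt1}, $\sigma_n\circ\varphi$ is the maximum of the forms $-\alpha_i$ belonging to the factors of $n$ outside $K$. So the weights at any $\varphi(v)$ are the numbers $-\alpha_i(v)$, and the argument applies to every $v$ at which these are distinct.
\end{proof}

Let $\Phi^+\subseteq E$ consist of the unit vectors positively proportional to these forms, and $\Phi^0$ of all unit normals to the walls of $\mathcal W$. The elements of $\Phi=\Phi^+\cup\Phi^0$ are called \emph{roots}. Thus $\ip{\alpha}{s}$ is positive on $\Phi^+$ and zero on $\Phi^0$. We denote the reflection in $\alpha^\perp$ by $\rho_\alpha$.

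\begin{pop}[Conical neighbourhoods]\label{pop:conical}
For each $x\in S(E)$ there is $\eps>0$ such that, for every frame $\varphi$, the Tits ball of radius $\eps$ about $\varphi(x)$ in $\partial X$ lies in $\partial\mathcal P(\varphi(\R x))$.
\end{pop}
\begin{proof}
Let $c>0$ be a lower bound for the absolute values of the non-zero weights at $\varphi(x)$. Consider any line $\ell$ in $P$ whose weights obey this bound, and put $M(\ell)=N_0(\ell)$ and
\[
Q(\ell)=M(\ell)\cdot(\mathcal P(\ell)\cap P)\subseteq\mathcal P(\ell)\,.
\]
By Corollary~\ref{cor:weights}, each $n\in N$ can be written as $mu^-u^+$, where $m\in M(\ell)$, all slopes of $h_{u^-}\circ\ell$ are at most $-c$, and all slopes of $h_{u^+}\circ\ell$ are at least $c$. (To put $m$ first, take inverses in the stabiliser of $\ell(\infty)$.) By Lemma~\ref{lem:cancel}, applied twice,
\begin{equation}\label{eq:threefactors}
h_n=\max\{h_m,h_{u^-},h_{u^+}\}+O(1)\qquad\text{on }\ell\,.
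\end{equation}

\underline{Step 1:} $\mathcal P(\ell)$ lies within a distance $R=R(c)$ of $Q(\ell)$.

Let $\gamma$ be a line in $X$ parallel to $\ell$. The map $r$ does not increase the Busemann functions of the two ends of $\ell$, and their sum is minimal exactly on $\mathcal P(\ell)$. So $r\gamma$ is a parallel line, and we may assume that $r\gamma=\ell$. Write $\gamma(t)=n_t\ell(t)$, and set $\delta(n,t)=\inf_{m\in M(\ell)}h_{mn}(\ell(t))$. By \eqref{eq:threefactors}, $\delta(n,\cdot)$ is within a constant $C_1$ of $\max\{h_{u^-},h_{u^+}\}\circ\ell$. Hence for $T>0$ and one of the choices $t'=t\pm T$,
\[
\delta(n_t,t')\geq\delta(n_t,t)+cT-2C_1\,.
\]
The element $n_{t'}^{-1}n_t$ moves $\ell(t')$ by at most $2T$, so its height there is at most some $C_2(T)$. Therefore $\delta(n_t,t')\leq\max\{\delta(n_{t'},t'),C_2\}+C$. The number $\delta^*=\sup_t\delta(n_t,t)$ is less than $+\infty$, since $\gamma$ is parallel to $\ell$. With $cT=2C_1+C+1$ we get $\delta^*+1\leq\max\{\delta^*,C_2\}$. So $\delta^*\leq C_2$, which bounds the distance from $\gamma(t)$ to $M(\ell)\ell(t)$.

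\underline{Step 2:} Suppose that the proposition fails. Then there are lines $\ell_i$ of the given type and points $q_i\notin\partial\mathcal P(\ell_i)$ with $\angle(q_i,\ell_i(\infty))\to0$. On the ray from $\ell_i(0)$ to $q_i$, choose $y_i$ at distance $R+R_0+1$ from $\mathcal P(\ell_i)$. Along these rays, the Busemann functions of $\ell_i(\pm\infty)$ have slopes tending uniformly to $\mp1$, and $d(\ell_i(0),y_i)\to\infty$. Use Step 1 to apply an element of $M(\ell_i)$, replace $\ell_i$ by a parallel line in $P$, and apply an element of $L$, so that $\ell_i\to\ell$ and $y_i\to y$. The rays converge to a line through $y$ parallel to $\ell$. By Step 1 and Corollary~\ref{cor:weights}\ref{wt2}, $y$ is within $R$ of a point $mz\in Q(\ell)$.

Decompose $m=m_iu_i^-u_i^+$ along $\ell_i$. As $h_m\circ\ell_i$ converges to a constant, \eqref{eq:threefactors} forces $h_{u_i^\pm}(z)\to-\infty$. Thus $m_iz\to mz$. By \ref{P3}, the distance from $y_i$ to $Q(\ell_i)$ is at most $R+R_0+o(1)$ for infinitely many $i$, a contradiction.
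\end{proof}

\begin{dfn}[Links]
Let $\varphi$ be a frame and $W\subseteq E$ a subspace. The \emph{link} $\Lambda_W=\Lambda_W^\varphi\subseteq\partial X$ is the boundary of the cross section of $\mathcal P(\varphi(W^\perp))$, with its own Tits metric. We write $N_W$ for the pointwise stabiliser of $\varphi(S(W^\perp))$ in $N$.
\end{dfn}

Thus $\Lambda_E=\partial X$, and $N_W$ consists of the elements whose factors $n_\alpha$ lie in $K$ for all $\alpha\notin W$. The set $\Lambda_W\cap\partial P$ is a building. Its apartments are the spheres $\varphi'(S(W))$, where $\varphi'$ runs through the frames agreeing with $\varphi$ on $S(W^\perp)$.

\begin{pop}[Polyhedral structure]\label{pop:links}
We have $\Lambda_W=N_W\cdot(\Lambda_W\cap\partial P)$. This space is discrete if $\dim W=1$ and connected if $\dim W\geq2$. For $x\in S(W)$, a ball about $\varphi(x)$ in $\Lambda_W$ coincides with a ball about the pole in the suspension $\{\varphi(\pm x)\}*\Lambda_{W\cap x^\perp}$. The boundary $\partial X$ is a geodesically complete, piecewise spherical complex of dimension $\dim E-1$, and the links of its cells are isometric to spaces $\Lambda_W^\varphi$.
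\end{pop}
\begin{proof}
The statement about balls follows from Proposition~\ref{pop:conical}, since $\Lambda_W$ is convex. We prove the first statement by induction on $\dim W$. If $s\in W^\perp$, and in particular if $W=0$, then $\mathcal P(\varphi(W^\perp))\subseteq P$ and there is nothing to show. Otherwise, let $\Omega$ be the right hand side. By induction and the compactness of $S(W)$, it contains a ball of fixed radius about each of its points. So it is a union of components of $\Lambda_W$. Let $p\in\Omega$ be the direction of the projection of $s$ to $W$. A point $v$ of another component is joined to $p$ by a line in the cross section. The product of this line with $\varphi(W^\perp)$ contains a line ending at $s$, so it lies in some $nP$. By Lemma~\ref{lem:heights}(iv), $n\in N_W$, and thus $v\in\Omega$.

Since $N_W$ fixes $p$, the link is connected if $\dim W\geq2$. Subdivide the apartments of $\partial P$ by the walls of all roots. By Proposition~\ref{pop:roots}, each $n\in N$ fixes a subcomplex, and $n\partial P$ meets $\partial P$ in exactly this subcomplex. So the $N$-translates of the cells form a complex with finitely many shapes. By the statement about balls and induction, its length metric is the Tits metric. Finally, the translates of apartments are full spheres that cover $\partial X$.
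\end{proof}

We record a consequence: if $x\in S(W)$ is orthogonal to no root in $W$, then a neighbourhood of $\varphi(x)$ in $\Lambda_W$ lies in $\varphi(S(W))$.

Call $W$ \emph{reducible} if $W=W_1\oplus W_2$ orthogonally, with $W_i\neq0$ and $\Phi\cap W\subseteq W_1\cup W_2$. An irreducible subspace of dimension at least $2$ is spanned by roots.

\begin{lem}[Reducible links]\label{lem:reducible}
If $W$ is reducible, then $\Lambda_W$ has diameter $\pi$ and has a non-empty proper closed subset containing all antipodes of its points.
\end{lem}
\begin{proof}
Let $\Omega_i$ be the union of the spheres $n\varphi'(S(W_i))$, with $n\in N_W$ and $\varphi'$ as above. We claim that all distances between $\Omega_1$ and $\Omega_2$ equal $\pi/2$. It suffices to consider $\varphi'(x_1)$ and $n\varphi'(x_2)$ with $x_i\in S(W_i)$, for a single frame $\varphi'$. Ordering the roots by a vector close to the projection of $s$ to $W_2$, we get $n=n_2n_1$ with $n_i\in N_{W_i}$. Here $n_1$ fixes $\varphi'(x_2)$ and $n_2$ fixes $\varphi'(x_1)$, which proves the claim. Every point lies on a quarter circle from $\Omega_1$ to $\Omega_2$. So the diameter is $\pi$, and $\Omega_1$ is the required subset.
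\end{proof}

\begin{lem}[A forbidden plane]\label{lem:forbidden}
There is no plane $\Pi\subseteq E$ whose roots are, up to sign, two orthogonal roots $a,a'\in\Phi^+$ and one root $\beta$ proportional to $a'-a$.
\end{lem}
\begin{proof}
Choose coordinates with $a,a'$ proportional to $(1,-1),(1,1)$, and $\beta=(0,1)$. The link $\Lambda_\Pi$ is a graph. Let $v,w,w'$ be the vertices of $\varphi(S(\Pi))$ at the angles $\pi$, $5\pi/4$ and $3\pi/4$. Then $N_a$ fixes $w$ and $N_{a'}$ fixes $w'$.

Whether $\beta$ lies in $\Phi^+$ or in $\Phi^0$, there is a circle $n\varphi'(S(\Pi))$ in $\Lambda_\Pi$ that meets $\varphi(S(\Pi))$ exactly in the upper half. Let $w''$ be its vertex at angle $5\pi/4$. Its root group for $a$ contains an element $m\in N_\Pi$ that fixes $w''$ and moves $v$. Order the roots by a vector close to $(1,0)$. If $m$ has a factor in $N_\beta$, then this factor comes last and fixes $v$. So $mv=m_1m_2v$ with, say, $m_1\in N_a$ and $m_2\in N_{a'}$. The other order is symmetric. The closed path
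\[
v,\quad w'',\quad mv,\quad m_1w',\quad m_1v,\quad w,\quad v
\]
has six edges of length $\pi/4$. It passes through $[v,w'']$ only once, because $mv\neq v$, and $m_1v=v$ implies $m_1\in K$. So $\Lambda_\Pi$ contains a cycle of length at most $3\pi/2$, contradicting the $\mathrm{CAT}(1)$ property.
\end{proof}

\section{Links of large diameter}
Two points of a link are called \emph{remote} if their distance is greater than $\pi$. A subspace $W$ of dimension at least $2$ is \emph{wide} if $\Lambda_W^\varphi$ contains remote points for some frame $\varphi$. By Lemma~\ref{lem:reducible}, wide subspaces are irreducible. Our aim is to show that wideness passes to larger irreducible subspaces. A diameter bound enters through the following observation.

\begin{lem}[Remote directions reach the same antipodes]\label{lem:remote}
Let $Z$ be a geodesic $\mathrm{CAT}(1)$ space of diameter $\pi$, and let $x,y\in Z$ be antipodes. Suppose that a ball about $x$ is isometric to a ball about the pole in the suspension of a $\mathrm{CAT}(1)$ space $\Lambda$. Let $V\subseteq\Lambda$ be the set of initial directions of geodesics from $x$ to $y$. If $u\in V$ and $v\in\Lambda$ is remote from $u$, then $v\in V$.
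\end{lem}
\begin{proof}
Let the ball have radius $3\eps$, and write $x_{v'}(t)$ for its meridians. Fix $t\in(0,\eps)$. Let $q$ be the point at distance $\pi-t$ from $x$ on the geodesic to $y$ with direction $u$. Choose $a\in(0,t)$ so small that every point within $2a$ of $x_v(t)$ has the form $x_{v'}(t')$ with $v'$ remote from $u$. The path from such a point through $x$ to $q$ is a local geodesic of length $\pi+t'-t$. Local geodesics of length at most $\pi$ are minimising, so
\[
|x_{v'}(t'),q|\geq\pi-|t'-t|\,.
\]
For $\delta\in(0,a)$, let $m=x_{v'}(t')$ be the point at distance $a$ from $x_v(t+\delta)$ on a geodesic to $q$. The diameter bound gives $|m,q|\leq\pi-a$, so $|t'-t|\geq a$. As $t'\geq t+\delta-a$, this means $t'\geq t+a$. Hence $m\to x_v(t+a)$ in $Z$ as $\delta\to0$, and $|x_v(t+a),q|\leq\pi-a$. Since $|x_v(t),q|=\pi$, some geodesic from $x_v(t)$ to $q$ starts outwards along the meridian. Meridians do not branch, so $|x_v(2\eps),q|=\pi-2\eps+t$. Let $t\to0$.
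\end{proof}

Now let $W'$ be a subspace of dimension at least $3$ which is not wide. For $x\in S(W')$ put $W_x=W'\cap x^\perp$, and call $x$ \emph{marked} if $W_x$ is wide. The roots in $W_x$ are called \emph{internal} for $x$, and the other roots in $W'$ \emph{external}. Let $B_x\subseteq S(W_x)$ be the open set of all $u$ such that, for some frame $\varphi$, the point $\varphi(u)$ has a remote point in $\Lambda^\varphi_{W_x}$. Define
\[
f_x=-\int_{B_x}u\,du\in W_x\,.
\]
None of these objects changes when $x$ is replaced by $-x$.

\begin{lem}[Internal reflections]\label{lem:internal}
Let $a$ be internal for $x$. Then $\ip{a}{f_x}\geq0$, with equality if $a\in\Phi^0$. In case of equality, $\rho_aB_x=B_x$ up to a null set.
\end{lem}
\begin{proof}
If $a\in\Phi^0$, then $\varphi\circ\rho_a$ is again a frame, so $B_x$ is $\rho_a$-invariant. Let $a\in\Phi^+$ and $\ip{a}{u}>0$. It suffices to show that if $\varphi(u)$ has a remote point, then so does $\varphi(\rho_au)$.

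By Corollary~\ref{cor:weights}\ref{wt3}, there are $n_j\in N_a$ whose heights at $o$ tend to $+\infty$. Then the lines $n_j\varphi(\R a)$, which end at $\varphi(a)$, leave every compact set. We claim that $n_j\varphi(-a)\to\varphi(a)$. Any other limit point in the discrete link $\Lambda_{\R a}$ is joined to $\varphi(a)$ by a line of rank one in the cross section. All lines with nearby ends then meet a fixed compact set \cite[Lemma III.3.1]{Bal95}, a contradiction. It follows that $n_j\varphi(\rho_au)\to\varphi(u)$. The set of points having a remote point is invariant under $N_a$ and open in the cone topology, so it contains $\varphi(\rho_au)$.
\end{proof}

\begin{lem}[External reflections]\label{lem:external}
Let $x$ be marked and $\beta$ external. Then $\rho_\beta x$ is marked, $f_{\rho_\beta x}=\rho_\beta f_x$, and $\rho_\beta a\in\pm\Phi$ for every internal root $a$.
\end{lem}
\begin{proof}
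This is clear for $\beta\in\Phi^0$. So let $\beta\in\Phi^+$, and assume without loss of generality that $\ip{\beta}{x}<0$. Fix a frame $\varphi$, suppress it from the notation, and choose $n\in N_\beta\setminus K$. The map which is the identity on $\{\beta\leq0\}$ and $n\rho_\beta$ on $\{\beta\geq0\}$ embeds $S(W')$ isometrically into $\Lambda_{W'}$. It sends $-x$ to $y=nx'$, where $x'=-\rho_\beta x$.

Let $V\subseteq\Lambda_{W_x}$ be the set of directions of geodesics from $x$ to $y$ in $\Lambda_{W'}$. Taking the direction at $y$ and applying $n^{-1}$ defines a map $\vartheta\colon V\to\Lambda_{W_{x'}}$. By the lune lemma, $V$ is $\pi$-convex and $\vartheta$ preserves angles. By construction, $V$ contains $S(W_x)$, and $\vartheta=\rho_\beta$ there.

Let $u\in S(W_x)$ have a remote point $v$. Then $v\in V$ by Lemma~\ref{lem:remote}. Suppose that $\rho_\beta u$ is orthogonal to no root in $W_{x'}$. A neighbourhood of $\vartheta u$ then consists of points $\vartheta u'$ with $u'\in S(W_x)$ remote from $v$. All of them have distance at least $\pi$ from $\vartheta v$, so $\vartheta u$ and $\vartheta v$ are remote. Hence $\rho_\beta B_x\subseteq B_{x'}$ up to a null set. So $x'$ is marked, equality holds by symmetry, and $f_{x'}=\rho_\beta f_x$.

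Now let $a$ be internal. Choose the frame and $u,v$ as above with $\ip{a}{u}<0$, which is possible by the proof of Lemma~\ref{lem:internal}. The hemisphere $\{a\leq0\}$ of $S(W_x)$ is a limit of other hemispheres in $\Lambda_{W_x}$ with the same boundary. This follows from \ref{P2} if $a\in\Phi^0$, and from Corollary~\ref{cor:weights}\ref{wt3} if $a\in\Phi^+$. One of them has an interior point $\hat u$ remote from $v$, and $\hat u\in V$ by Lemma~\ref{lem:remote}. For each $w\in S(W_x\cap a^\perp)$, the segment $[w,\hat u]$ lies in $V$ and meets $S(W_x)$ only at $w$. Its image under $\vartheta$ meets $S(W_{x'})$ only at $\rho_\beta w$. So $\rho_\beta w$ is orthogonal to a root in $W_{x'}$. There are finitely many roots, so one of them is orthogonal to all these points, and it equals $\pm\rho_\beta a$.
\end{proof}

\begin{pop}[Propagation of wideness]\label{pop:propagation}
Let $W\subseteq W'$ be subspaces with $\dim W'=\dim W+1$. If $W$ is wide and $W'$ is irreducible, then $W'$ is wide.
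\end{pop}
\begin{proof}
Suppose not, and let $x\in S(W')$ be normal to $W$, so that $x$ is marked. We show that $f_x$ is both non-zero and zero.

\underline{Step 1:} $f_x\neq0$.

There are finitely many marked points, since wide subspaces are spanned by roots. By Lemma~\ref{lem:external}, they are permuted by the group generated by the reflections in all roots of $W'$. This group acts irreducibly on $W'$, so it is finite. If $f_x=0$, then by Lemma~\ref{lem:internal} the set $B_x$ contains a whole orbit of the group generated by the internal reflections. Let $u$ be a point of this orbit with $\ip{u}{s}$ maximal. Then $\ip{a}{u}\geq0$ for all $a\in\Phi^+\cap W$. So, for every frame, $N_W$ fixes $\varphi(u)$. As the building $\Lambda_W\cap\partial P$ has diameter $\pi$, Proposition~\ref{pop:links} shows that $\varphi(u)$ has no remote point, a contradiction.

\underline{Step 2:} If an internal root $a$ is not orthogonal to an external root $\beta$, then $\ip{a}{f_x}=0$.

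Suppose that $\ip{a}{f_x}>0$, and let $\Pi$ be the plane spanned by $a$ and $\beta$. Let $\mathcal R$ be the set of all $c\in\pm\Phi\cap\Pi$ for which there is a marked point $x'$, orthogonal to $c$ but not to $\Pi$, with $\ip{c}{f_{x'}}>0$. Then $a\in\mathcal R$, and $\mathcal R\subseteq\Phi^+$ by Lemma~\ref{lem:internal}. Each root $\gamma\neq\pm c$ in $\Pi$ is external for $x'$. By Lemma~\ref{lem:external},
\begin{equation}\label{eq:R}
\rho_\gamma c\in\mathcal R\qquad\text{for all }c\in\mathcal R\text{ and }\gamma\in\Phi\cap\Pi\text{ with }\gamma\neq\pm c\,.
\end{equation}
In particular, $\mathcal R$ contains $a'=\rho_\beta a\neq\pm a$. The set $\pm\mathcal R$ is invariant under its own reflections, so $\mathcal R$ spans $m\geq2$ equally spaced lines. It lies in the open half-plane $\ip{\cdot}{s}>0$. If $m\geq3$, it therefore contains distinct $b,c$ with $\ip{b}{c}\geq1/2$. But then
\[
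\rho_bc+\rho_cb=(1-2\ip{b}{c})(b+c)
\]
does not lie in this half-plane, contradicting \eqref{eq:R}. So $\mathcal R=\{a,a'\}$ with $a\perp a'$. By \eqref{eq:R}, the reflection in any other root of $\Pi$ exchanges $a$ and $a'$. This contradicts Lemma~\ref{lem:forbidden}.

\underline{Step 3:} $f_x=0$.

Let $\Phi_1$ be the set of internal roots covered by Step 2. It is non-empty because $W'$ is irreducible. Let $a\in\Phi_1$, with $\beta$ as in Step 2. Then $\rho_\beta a$ is, up to sign, an external root. An internal root outside $\Phi_1$ is orthogonal to $\beta$ and to $\rho_\beta a$, hence to $a$. Since $W$ is irreducible, $\Phi_1=\Phi\cap W$. These roots span $W$, so $f_x=0$.
\end{proof}

\section{Rigidity theorem}
We can now assemble the proof of Theorem~\ref{thm:intro}, which we state in the equivalent form of a dichotomy.

\begin{thm}[Diameter rigidity with a fixed point at infinity]\label{thm:main}
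Let $X$ be a Hadamard space which is not a non-trivial product. Suppose that a group acts cocompactly by isometries on $X$ and fixes a point of $\partial X$. Then either $X$ contains a line that bounds no flat half-plane, or $X$ is a symmetric space or Euclidean building of rank at least $2$.
\end{thm}
\begin{proof}
Pass to the closure of the group, and suppose that every line bounds a flat half-plane. Then $X$ is not a line, $\partial X=\Lambda_E$ has diameter $\pi$, and $\dim E\geq2$. By Theorem~\ref{thm:recognition}\ref{Leeb}, it suffices to show that $\partial X$ is a join or a building. If $E$ is reducible, this follows from Lemma~\ref{lem:reducible} and Theorem~\ref{thm:recognition}\ref{Lyt}.

Let $E$ be irreducible, and suppose that there is a wide subspace. Choose one, $W$, of maximal dimension. Since $E$ is not wide, there is a root $\beta\notin W\cup W^\perp$. Then $W+\R\beta$ is irreducible, and hence wide by Proposition~\ref{pop:propagation}, a contradiction. So no plane is wide. By Proposition~\ref{pop:links}, the complex $\partial X$ satisfies the assumptions of Theorem~\ref{thm:recognition}\ref{CL}, and it is a building.
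\end{proof}

\begin{cor}[Cocompact Hadamard spaces]\label{cor:cocompact}
Let $X$ be a Hadamard space whose Tits boundary has diameter $\pi$ and whose isometry group acts cocompactly. Suppose that $\Isom(X)$ is non-unimodular, or not totally disconnected, or discrete. This holds, for example, if it is a Lie group. Then $X$ is a non-trivial product, a symmetric space or a Euclidean building.
\end{cor}
\begin{proof}
Assume that $X$ is not a product. If $\Isom(X)$ fixes a point at infinity, apply Theorem~\ref{thm:main}. Otherwise $\Isom(X)$ is unimodular by \cite[Theorem M]{CM13}, and by \cite[Theorem 1.1]{CM09} either $X$ is a symmetric space or $\Isom(X)$ is totally disconnected. In the latter case it is discrete by assumption, and the conclusion is the diameter rigidity theorem for geometric actions \cite[Theorem A]{CLS26a}.
\end{proof}

\begin{rem}[On the remaining cases]
Two cases of the conjecture in \cite{BB08} are not treated here: cocompact isometry groups that are totally disconnected, non-discrete and without fixed point at infinity, and groups that have full limit set on a space which is not cocompact. Several steps of \cite{CLS26a} use only cocompactness, as pointed out in \cite{CLS26b}, so the first case may be accessible by those methods.
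\end{rem}

\end{document}
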